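\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Optimal quasiconformal compression of measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{P}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\id}{\mathrm{id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
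\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract}
Let $\mu$ be a Radon measure on $\R^d$, $d\geq 2$, with $\Hd\mu<d$. We prove that quasiconformal self-maps of $\R^d$ can make the dimension of $\mu$ arbitrarily small, and we find the optimal rate for every $\mu$: the supremum of $1/\Hd F_\sharp\mu-1/d$ over all $K$-quasiconformal maps $F$ is comparable to
\[ K^{1/(d-1)}\left(\frac{1}{\Hd\mu}-\frac1d\right), \]
with constants depending only on $d$. The same holds for packing dimension. This extends a theorem of Bate and Orponen from certain product measures to all measures of dimension less than $d$. It also shows, in every dimension, that a quasiconformal map can send almost all of a hyperplane to a set of arbitrarily small dimension.
\end{abstract}

\maketitle

\section{Introduction}

The paper concerns the following two notions. Throughout, $d\geq 2$.

\begin{definition}[Quasiconformal maps]
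Let $\sigma_1(A)\geq\dots\geq\sigma_d(A)$ denote the singular values of a $d\times d$ matrix $A$. A sense-preserving homeomorphism $F\colon\R^d\to\R^d$ is \emph{$K$-quasiconformal} if $F\in W^{1,d}_{\mathrm{loc}}$ and
\[ K^{-1}\sigma_1(DF)^d\leq\det DF\leq K\sigma_d(DF)^d\quad\text{almost everywhere.} \]
\end{definition}

Such a map is quasisymmetric, and its inverse is again $K$-quasiconformal.

\begin{definition}[Dimensions of measures]
Let $\dim$ be either Hausdorff dimension $\Hd$ or packing dimension $\Pd$. For a Radon measure $\mu$, set
\[ \dim\mu:=\inf\{\dim A: A\text{ is Borel and }\mu(A^c)=0\}. \]
The \emph{conformal dimension} of $\mu$ is the infimum of $\Hd f_\sharp\mu$ over all quasisymmetric maps $f$ from the support of $\mu$ to a metric space.
\end{definition}

Bishop and Tyson \cite{BT} showed that no quasisymmetric map lowers the Hausdorff dimension of a compact set of the form $[0,1]\times E$. Bate and Orponen found that measures on such sets can behave quite differently \cite[Theorem 1.6]{BO}:

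\begin{thm}[Bate--Orponen]\label{BOthm}
Let $0\leq t<d-1$. There is a compact set $E\subset\R^{d-1}$ with $0<\calH^t(E)<\infty$ such that $\inf_F\Hd F_\sharp(\calH^{1+t}|_{[0,1]\times E})=0$, where $F$ ranges over the quasisymmetric embeddings of $[0,1]\times E$ into $\R^d$.
\end{thm}

Their sets $E$ are specially constructed, and far from Ahlfors regular. If the target may be any metric space, much more is now known. Tukia \cite{Tu} had shown that Lebesgue measure on $[0,1]$ has conformal dimension zero. Orponen \cite{Or} proved this for all Radon measures on $\R$, and Romney \cite{Ro} for Lebesgue measure on $[0,1]^d$. Recently, Qiu and Wang \cite{QW} proved that the conformal dimension of a locally finite measure is always zero or infinite, and in particular zero in $\R^d$. This answered both questions posed in \cite{BO}.

The targets in \cite{Ro,QW} are abstract metric spaces, whereas the target in Theorem \ref{BOthm} is the original space $\R^d$. Less is known under that constraint. By a theorem of Kovalev \cite{Ko}, the dimension of a set, and hence of a measure, can be made arbitrarily small by self-maps of $\R^d$ if it is less than one to begin with. For area measure on a hyperplane in $\R^d$, $d\geq 3$, a problem attributed to Gehring asks merely whether a quasiconformal map can send a set of positive area to an $\calH^{d-1}$-null set. Ntalampekos and Romney \cite{NR} constructed such a map for $d=3$. They left open the case $d\geq4$, and whether the image can have dimension less than one.

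There is also an obstruction that is absent for abstract targets. By the work of Gehring and V\"ais\"al\"a \cite{Ge,GV}, a $K$-quasiconformal map changes the quantity $1/\Hd A-1/d$ by at most a bounded factor. In the plane, Astala \cite{As} proved that the best factor is $K$; his extremal examples are carefully designed Cantor sets. Our main result says that, up to a constant, \emph{every} measure is extremal, in every dimension.

\begin{thm}\label{main}
For each $d\geq2$ there is a constant $C_d$ with the following property. Let $\dim\in\{\Hd,\Pd\}$, let $\mu$ be a Radon measure on $\R^d$ with $\dim\mu>0$, and let $K\geq1$. Then
\[ \frac{K^{\frac1{d-1}}}{C_d}\left(\frac1{\dim\mu}-\frac1d\right)\leq\sup_F\left(\frac1{\dim F_\sharp\mu}-\frac1d\right)\leq C_dK^{\frac1{d-1}}\left(\frac1{\dim\mu}-\frac1d\right), \]
where the supremum is over all $K$-quasiconformal maps $F\colon\R^d\to\R^d$.
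\end{thm}

The new part is the first inequality. The second follows by tracking constants in classical arguments, see Appendix \ref{app}. Letting $K\to\infty$ gives a dichotomy.

\begin{cor}\label{dichotomy}
The infimum of $\dim F_\sharp\mu$ over all quasiconformal maps $F\colon\R^d\to\R^d$ is $0$ if $\dim\mu<d$, and $d$ if $\dim\mu=d$. In particular, the following hold for every $\epsilon>0$.
\begin{enumerate}
\item[\textup{(a)}] Let $E\subset\R^{d-1}$ be any Borel set with $\Hd E<d-1$, and let $\nu$ be any Radon measure carried by $[0,1]\times E$. Then $\Hd F_\sharp\nu<\epsilon$ for some quasiconformal map $F\colon\R^d\to\R^d$.
\item[\textup{(b)}] There are a Borel set $B\subset\R^{d-1}\times\{0\}$ of full $\calH^{d-1}$ measure and a quasiconformal map $F\colon\R^d\to\R^d$ with $\Pd F(B)<\epsilon$.
\end{enumerate}
\end{cor}

By (a), Theorem \ref{BOthm} holds for every $E$ with $0<\calH^t(E)<\infty$, and with globally defined maps. Part (b) settles Gehring's problem in all dimensions, and answers the question in \cite{NR} on images of dimension less than one.

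\begin{remark}
The introduction of \cite{NR} says that a lower bound of Heinonen and Koskela \cite[Theorem A]{HK} rules out images of arbitrarily small dimension. For fixed $K$ this is correct, by the second inequality in Theorem \ref{main}, but part (b) shows that no lower bound is uniform in $K$. To our knowledge the bound in \cite{HK} depends on $K$; we have not been able to consult the original.
\end{remark}

The first inequality in Theorem \ref{main} comes from a pointwise statement. Given a translate of the dyadic grid, let $Q_n(x)$ be its cube of side length $2^{-n}$ containing $x$. Write $\Theta(Q):=\mu(Q)/|Q|$, where $|Q|$ is the volume of $Q$.

\begin{thm}\label{technical}
There are constants $c>0$ and $K_0\geq1$, depending only on $d$, such that the following holds. For every Radon measure $\mu$ on $\R^d$ and every $K\geq K_0$, there are a translate of the dyadic grid and a $K$-quasiconformal map $F\colon\R^d\to\R^d$ such that, for $\mu$ almost every $x$,
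\[ \diam F(Q_n(x))\leq 2^{-n+o(n)}\,\Theta(Q_n(x))^{-cK^{1/(d-1)}},\qquad n\to\infty. \]
\end{thm}

We point out two limitations. Because of the constant $C_d$, the results give no compression for $K$ close to $1$. Also, $F$ depends on $\mu$, whereas for the special sets $E$ of \cite[Theorem 1.7]{BO}, one embedding works for all products of length measure with a measure on $E$.

\subsection{Notation}
Constants $c,C>0$, and the implicit constants in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $d$ unless a subscript indicates otherwise. Terms $o(n)$ may depend on everything, including the point $x$. Balls are closed. Dyadic cubes are half-open, $\ell(Q)$ is the side length of $Q$, and $\calD_n$ consists of the cubes of side length $2^{-n}$ in the grid under discussion. We write $|\cdot|$ for the operator norm of linear and bilinear maps.

We use two standard laws of large numbers. Real random variables $Y_k$ satisfy $\sum_{k<n}Y_k=o(n)$ almost surely under either of the following assumptions.
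\begin{enumerate}
\item[(L1)] They are uniformly bounded, and $\E[Y_kY_l]=0$ whenever $|k-l|$ exceeds a fixed number.
\item[(L2)] They are martingale differences with $\sum_{k\geq1}k^{-2}\E[Y_k^2]<\infty$.
\end{enumerate}

\subsection{Outline of the proof}
The map $F$ is built by modifying the identity inside smaller and smaller cubes. Compression comes from the radial stretch $|y|^{H-1}y$, with $H\sim K^{1/(d-1)}$, which shrinks a ball by the factor $2^{1-H}$ and distorts a surrounding annulus. In the classical Cantor set examples \cite{GV,As}, the distorted regions carry no mass. For us they may carry a lot, so the distortion has to be undone at smaller scales before we can compress again. This theme, together with the use of a law of large numbers, appears in \cite{NR}, where the distortion along a plane is undone by folding the plane in $\R^3$.

We remove the radial stretch from a definite proportion of the mass at the cost of a bounded amount of additional distortion elsewhere. The main task is to stop the additional distortion from accumulating. To this end we construct a distortion function $\Phi$ with the following property. Wherever $\Phi$ is large, either its gradient is an invertible matrix, or $\Phi$ is strictly concave in a rank-one direction tangent to its level set. In the first case, any non-uniformity of $\mu$ can be used to lower the $\mu$-average of $\Phi$. In the second case, a rapid oscillation lowers it. The second mechanism is inspired by Iwaniec's discovery \cite{Iw} that the linear dilatation is not rank-one convex for $d\geq3$. Rank-one oscillations are also the basic tool of convex integration, see for instance \cite{AFS}.

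These corrections keep $\Phi$ below a fixed threshold everywhere. A supermartingale argument then shows that the number of compressions near a typical point is at least proportional to a square function measuring the non-uniformity of $\mu$. In a randomly translated grid, that square function dominates $\log\Theta(Q_n(x))$. This last step is in the spirit of local entropy averages \cite{HS}.

\section{Constructions}

Fix a non-zero Radon measure $\mu$ on $\R^d$.

\subsection{Construction of the grid}
Let $m\geq2$ be an integer, to be chosen in Proposition \ref{square}. For a cube $Q$, let $Q^\circ$ be the concentric closed cube of side length $(1-2^{-m})\ell(Q)$. If $\mu(Q)>0$, let $\mu^Q$ be the image of $\mu|_Q/\mu(Q)$ under the homothety from $Q$ to $[0,1)^d$.

\begin{definition}[The coefficients $\alpha$ and $\beta$]
If $\mu(Q^\circ)\geq2^{-d-1}\mu(Q)>0$, set
\[ \alpha(Q):=\sup\left\{\left|\int\nabla\psi\,d\mu^Q\right|:\psi\in C_c^\infty((0,1)^d),\ |\nabla\psi|\leq1,\ |D^2\psi|\leq1\right\}. \]
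Otherwise set $\alpha(Q):=0$. Further, set
\[ \beta(Q):=\sum_{P\text{ child of }Q}\left|\frac{\mu(P)}{\mu(Q)}-2^{-d}\right| \]
if $\mu(Q)>0$, and $\beta(Q):=0$ otherwise. Thus $\alpha\leq1$ and $\beta\leq2$.
\end{definition}

The numbers $\beta$ control the growth of $\Theta$, but the construction of the map can only exploit the numbers $\alpha$. The next lemma compares the two. Let $L(Q)$ be the union of the dyadic subcubes of $Q$ of side length $2^{-m}\ell(Q)$ whose closures meet the boundary of a child of $Q$. Then
\[ \pi_m:=|L(Q)|/|Q|\leq4d\,2^{-m}. \]

\begin{lemma}\label{haar}
If $Q\in\calD_k$ and $\mu(Q)>0$, then
\[ \beta(Q)\leq C_m\alpha(Q)+C\sum_{j\geq m}2^{m-j}\sum_{\substack{P\in\calD_{k+j}\\P\subset L(Q)}}\beta(P)\frac{\mu(P)}{\mu(Q)}, \]
where $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
We may assume that $Q=[0,1)^d$ and $\mu(Q)=1$. Suppose first that $\mu(Q^\circ)<2^{-d-1}$. The cubes $P\in\calD_m$ in $Q$ which touch $\partial Q$ lie in $L(Q)$ and cover $Q\setminus Q^\circ$. Each of them has a child inside $Q^\circ$. Summing over these cubes,
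\[ \sum_P\beta(P)\mu(P)\geq2^{-d}(1-\mu(Q^\circ))-\mu(Q^\circ)\geq2^{-d-2}, \]
and the claim follows from $\beta(Q)\leq2$.

Suppose then that $\mu(Q^\circ)\geq2^{-d-1}$. Take the function which equals $\operatorname{sign}(\mu(P)-2^{-d})$ on each child $P$ of $Q$, and subtract its Lebesgue mean. The resulting function $u$ satisfies $|u|\leq2$ and $\int_Qu\,d\mu=\beta(Q)$.

Consider the four dyadic subintervals of $[0,1]$ of length $2^{-m}$ adjacent to $0$, $\frac12$ or $1$. Choose a smooth function $\zeta$ on $[0,1]$ which vanishes near these three points, has mean $1$ on each of the four intervals, and equals $1$ elsewhere. Rescaling a fixed profile, we can arrange that $|\zeta|\lesssim1$ and $|\zeta'|\lesssim2^m$. Set $g(x):=u(x)\zeta(x_1)\cdots\zeta(x_d)$.

Then $g\in C_c^\infty((0,1)^d)$ has Lebesgue integral zero, so $g=\sum_i\partial_i\psi_i$ for some $\psi_i\in C_c^\infty((0,1)^d)$. For fixed $m$ there are only finitely many possible functions $g$. Hence $|\int g\,d\mu|\leq C_m\alpha(Q)$.

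Let $g_j$ be obtained by replacing $g$ with its Lebesgue mean on each cube of $\calD_j$. Then $g_m=u$, and $g_j\to g$ uniformly. Let $P\in\calD_j$ be a subcube of $Q$, with $j\geq m$. If $P\not\subset L(Q)$, then $g$ is constant on $P$, and $g_{j+1}=g_j$ there. In any case, $g_{j+1}-g_j$ has Lebesgue mean zero on $P$, is constant on the children of $P$, and is $O(2^{m-j})$. Therefore
\[ \left|\int_P(g_{j+1}-g_j)\,d\mu\right|\lesssim2^{m-j}\beta(P)\mu(P). \]
Integrating $u=g-\sum_{j\geq m}(g_{j+1}-g_j)$ against $\mu$ completes the proof.
\end{proof}

In a random grid, the error term can be absorbed.

\begin{proposition}\label{square}
If $m$ is large enough, depending only on $d$, then there is a translate of the dyadic grid such that
\[ \log\Theta(Q_n(x))\leq C\sum_{k<n}\alpha(Q_k(x))^2+o(n)\quad\text{for $\mu$ almost every }x. \]
\end{proposition}

\begin{proof}
Translate the standard grid by a uniformly random vector $z\in[0,1)^d$. Write $\alpha_k(x):=\alpha(Q_k(x))$ and $\beta_k(x):=\beta(Q_k(x))$, and let $e_k(x)$ be the indicator of the event $x\in L(Q_k(x))$. Let $\E_k$ denote $\mu$-averaging over the cubes of $\calD_k$. By Lemma \ref{haar} and Cauchy--Schwarz,
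\begin{equation}\label{sq1}
\beta_k^2\leq C_m\alpha_k^2+C\sum_{j\geq m}2^{m-j}\,\E_k[\beta_{k+j}^2e_k].
\end{equation}

Fix $j\geq m$. We apply (L1) twice. First fix $z$, and let $x$ be distributed according to the normalised restriction of $\mu$ to a cube in $\calD_0$. The variables $\beta_{k+j}^2e_k-\E_k[\beta_{k+j}^2e_k]$ are annihilated by $\E_k$ and are constant on the cubes of $\calD_{k+j}$. So they satisfy (L1).

Next fix $x$, and let $z$ be random. The binary digits $\xi_1,\xi_2,\ldots\in\{0,1\}^d$ of $x-z$ modulo $1$ are independent and uniformly distributed. The variable $e_k$ depends only on $\xi_{k+1},\dots,\xi_{k+m}$, and has mean $\pi_m$. The cube $Q_{k+j}(x)$ is determined by the position of $x$ inside it, so $\beta_{k+j}$ depends only on the digits $\xi_i$ with $i>k+j$. Thus $\beta_{k+j}^2(e_k-\pi_m)$ is a function of $(\xi_i)_{i>k}$ whose conditional mean given $(\xi_i)_{i>k+m}$ is zero. These variables also satisfy (L1).

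By Fubini's theorem, we can fix $z$ so that, for $\mu$ almost every $x$ and all $j\geq m$,
\[ \sum_{k<n}\E_k[\beta_{k+j}^2e_k]=\pi_m\sum_{k<n}\beta_{k+j}^2+o(n)=\pi_m\sum_{k<n}\beta_k^2+o(n). \]
The errors are at most $4n$ in absolute value, so by dominated convergence they may be summed against $2^{m-j}$. Now \eqref{sq1} gives
\[ \sum_{k<n}\beta_k^2\leq C_m\sum_{k<n}\alpha_k^2+C\pi_m\sum_{k<n}\beta_k^2+o(n). \]
Fix $m$ with $C\pi_m\leq\frac12$. Then $\sum_{k<n}\beta_k^2\leq2C_m\sum_{k<n}\alpha_k^2+o(n)$.

Finally, the variables $Y_k:=\Theta(Q_{k+1}(x))/\Theta(Q_k(x))-1$ are bounded. If $p_1,\dots,p_{2^d}$ are the relative masses of the children of $Q_k(x)$, then
\[ \E_kY_k=2^d\sum_i(p_i-2^{-d})^2\leq2^d\beta_k^2. \]
Using $\log(1+Y_k)\leq Y_k$, and (L1) for $Y_k-\E_kY_k$, we get $\log\Theta(Q_n(x))\leq2^d\sum_{k<n}\beta_k^2+o(n)$ for $\mu$ almost every $x$. The proposition follows.
\end{proof}

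The integer $m=m(d)$ and the grid are fixed from now on.

\subsection{Construction of the distortion function}
Let $A$ be a matrix with $\det A>0$. Let $\wedge^iA$ be the matrix of its $i\times i$ minors, and let $\|\cdot\|$ be the Hilbert--Schmidt norm. Define
\[ \Phi(A):=\sum_{i=1}^{d-1}\left(\frac{\|\wedge^iA\|}{(\det A)^{i/d}}\right)^{\gamma_i},\qquad\gamma_i:=\frac1{2i(d-i)}. \]
The function $\Phi\geq1$ is smooth. It is unchanged if $A$ is multiplied by a positive scalar, or by a rotation on either side. Since $\|\wedge^iA\|\sim\sigma_1(A)\cdots\sigma_i(A)$, it is bounded on a set of matrices if and only if $\sigma_1/\sigma_d$ is.

Define a matrix $N_A$ and a quadratic form $q_A$ by the Taylor expansion
\[ \Phi(A(I+B))=\Phi(A)+\langle N_A,B\rangle+q_A(B)+O_A(|B|^3), \]
where $\langle N,B\rangle:=\operatorname{tr}(N^TB)$. Note that $\langle N,ab^T\rangle=a\cdot Nb$ for $a,b\in\R^d$.

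\begin{lemma}\label{alternative}
There are $R_0\geq\Phi(I)$ and $c_0>0$, depending only on $d$, such that every $A$ with $\Phi(A)\geq R_0$ has one of the following properties.
\begin{enumerate}
\item[\textup{(I)}] $|N_A\xi|\geq c_0|\xi|$ for all $\xi\in\R^d$.
\item[\textup{(II)}] There are unit vectors $a,b$ with $a\cdot N_Ab=0$ and $q_A(ab^T)\leq-c_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there are matrices $A_k$ with $T_k:=\log\Phi(A_k)\to\infty$ for which both properties fail with $c_0=1/k$. By the invariance of $\Phi$, we may assume that $A_k$ is diagonal, with positive non-increasing entries and determinant $1$. Passing to a subsequence, assume that the $i$th term of $\Phi(A_k)$, divided by $\Phi(A_k)$, converges to some $w_i\geq0$. Then $\sum_iw_i=1$.

We claim that $\sigma_i(A_k)/\sigma_{i+1}(A_k)\to\infty$ whenever $w_i>0$. Put $u_j:=\log(\sigma_1(A_k)\cdots\sigma_j(A_k))$, so that $u_0=u_d=0$. Then $u_j\leq2j(d-j)T_k$ for all $0\leq j\leq d$. If $w_i>0$, then $u_i-2i(d-i)T_k$ stays bounded as $k\to\infty$. So
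\[ \log\frac{\sigma_i(A_k)}{\sigma_{i+1}(A_k)}=2u_i-u_{i-1}-u_{i+1} \]
is at least $4T_k$ minus a bounded quantity, which proves the claim.

If $w_i>0$, it follows that $\wedge^iA_k/\|\wedge^iA_k\|$ tends to the orthogonal projection onto the span of $e_1\wedge\dots\wedge e_i$. Also, $\|M\wedge^i(I+B)\|$ is a smooth positive function of $(M,B)$ on the compact set $\{\|M\|=1,\ |B|\leq\frac12\}$. Consequently, the functions $B\mapsto\Phi(A_k(I+B))/\Phi(A_k)$ converge in $C^2$ near $0$ to
\[ h(B):=\sum_{i=1}^{d-1}w_i\left(\frac{v_i(B)}{\det(I+B)^{i/d}}\right)^{\gamma_i}, \]
where $v_i(B)$ is the length of the exterior product of the first $i$ rows of $I+B$. The gradient of $h$ at $0$ is
\[ N:=\sum_iw_i\gamma_i\left(\Pi_i-\tfrac idI\right), \]
where $\Pi_i$ is the projection onto the first $i$ coordinates. If only one $w_i$ is non-zero, then $N$ is invertible. In that case (I) holds for all large $k$ with a fixed constant, a contradiction.

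Suppose that at least two of the $w_i$ are non-zero. Then we can choose real numbers $p_0,\dots,p_d$ with
\[ p_0=p_d=0,\qquad\sum_iw_i\gamma_ip_i=0,\qquad\sum_iw_ip_i^2>0. \]
For small $\epsilon>0$, define $a,b\in\R^d$ by $a_j:=\epsilon^{-j}(p_j-p_{j-1})$ and $b_j:=\epsilon^j$. Then $\det(I+sab^T)=1+sp_d=1$, and
\[ v_i(sab^T)^2=(1+sp_i)^2+s^2\epsilon_i,\qquad\epsilon_i:=\Big(\sum_{j\leq i}a_j^2\Big)\Big(\sum_{j>i}b_j^2\Big). \]
Here $\epsilon_i\to0$ as $\epsilon\to0$. At $s=0$, the function $s\mapsto h(sab^T)$ has first derivative $a\cdot Nb=\sum_iw_i\gamma_ip_i=0$, and second derivative
\[ \sum_iw_i\gamma_i\big((\gamma_i-1)p_i^2+\epsilon_i\big). \]
Since $\gamma_i\leq\frac12$, we can fix $\epsilon$ so that this is negative.

The first coordinate of $Nb$ is positive, so $Nb\neq0$. Hence the orthogonal projection $a^{(k)}$ of $a$ onto $(N_{A_k}b)^\perp$ tends to $a$. After normalisation, the vectors $a^{(k)}$ and $b$ satisfy (II) for all large $k$ with a fixed constant. This is again a contradiction.
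\end{proof}

We now fix a number $R=R(d)\geq2R_0$ so large that
\begin{equation}\label{defR}
\Phi(A)\leq R_0\ \text{ and }\ \frac{\sigma_1(A')}{\sigma_d(A')}\leq9\,\frac{\sigma_1(A)}{\sigma_d(A)}\quad\Longrightarrow\quad\Phi(A')\leq R/2.
\end{equation}

\subsection{Construction of the map}
Fix $H\geq2$. We stress that the implicit constants do not depend on $H$. Write
\[ S(y):=|y|^{H-1}y\quad\text{and}\quad\Omega:=\{y\in\R^d:\tfrac12<|y|<1\}. \]
On $\overline\Omega$ we have $|DS|\leq H$ and $\sigma_1(DS)/\sigma_d(DS)=H$.

For a cube $Q$ and a smooth map $\Psi\colon\overline Q\to\R^d$ with $\det D\Psi>0$, define
\[ t_\Psi(x):=1-\frac{\Phi(D\Psi(x))}{R}\quad\text{and}\quad\omega_Q(\Psi):=\ell(Q)\max_{\overline Q}|(D\Psi)^{-1}D^2\Psi|. \]
The first quantity is the room left below the threshold $R$, and the second measures how far $\Psi$ is from being affine. Gr\"onwall's inequality along a line segment gives
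\begin{equation}\label{gronwall}
|D\Psi(x)^{-1}D\Psi(y)-I|\leq\exp\left(\omega_Q(\Psi)\frac{|x-y|}{\ell(Q)}\right)-1,\qquad x,y\in\overline Q.
\end{equation}

\begin{definition}[Charts]
Let $Q$ be a dyadic cube with $\mu(Q)>0$. A \emph{chart} on $Q$ consists of $z\in\R^d$, $\lambda>0$, $\Gamma\in\{\id,S\}$, a smooth injective map $\Psi\colon\overline Q\to\R^d$ with $\det D\Psi>0$, and a number $\rho\geq0$, subject to the following conditions.
\begin{enumerate}
\item[(C1)] If $\Gamma=S$, then $\Psi(\overline Q)\subset\Omega$.
\item[(C2)] $t_\Psi>0$ on $\overline Q$.
\item[(C3)] $\omega_Q(\Psi)\leq\rho\min_{\overline Q}t_\Psi$.
\end{enumerate}
The chart \emph{represents} the map $G=z+\lambda\,\Gamma\circ\Psi$ on $\overline Q$. We attach to it the numbers
\begin{align*}
V(Q)&:=\frac1{\mu(Q)}\int_Q\frac{d\mu}{t_\Psi}\geq1,\qquad W(Q):=\log(1+\rho^2),\\
\Lambda(Q)&:=\frac1{\mu(Q)}\int_Q\log\big(\lambda(\det D\Psi)^{1/d}\big)\,d\mu.
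\end{align*}
We also set $\iota(Q):=1$ if $\Gamma=S$, and $\iota(Q):=0$ if $\Gamma=\id$.
\end{definition}

No cube will receive more than one chart, so the notation is unambiguous. A \emph{step} starts from a chart on $Q$ representing $G$, and produces
\begin{itemize}
\item a bi-Lipschitz homeomorphism $\varphi$ of $\overline Q$ which is the identity near $\partial Q$;
\item disjoint dyadic cubes $P\subsetneq Q$ of positive measure, called the \emph{successors} of $Q$, which cover $\mu$ almost all of $Q$;
\item a chart on each successor $P$, representing $G\circ\varphi$ on $\overline P$.
\end{itemize}
For a function $Y$ of the successor, write $\E_QY:=\sum_PY(P)\mu(P)/\mu(Q)$. We abbreviate $\Delta Y:=Y(P)-Y(Q)$ and $j(P):=\log_2(\ell(Q)/\ell(P))$.

Let $\tau=\tau(d)>0$ be a small constant, to be fixed in Lemma \ref{correct}. A chart is \emph{ready} if
\[ \alpha(Q)>0\quad\text{and}\quad\rho\leq\tau^2\alpha(Q). \]
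Below, $A$ denotes the value of $D\Psi$ at the centre of $Q$. By \eqref{gronwall}, if $\tau$ is small, then every ready chart satisfies
\begin{equation}\label{nearaffine}
|A^{-1}D\Psi-I|\leq\tfrac12\quad\text{on }\overline Q.
\end{equation}
There are four kinds of steps: waiting, correcting, compressing and flattening.

\subsubsection{Waiting}
If the chart is not ready, we take $\varphi=\id$. The successors are the children of $Q$ of positive measure. They inherit the chart of $Q$, with $\rho$ replaced by $\rho/2$. Either $\alpha(Q)=0$ or $\rho>\tau^2\alpha(Q)$, and therefore
\begin{equation}\label{wait}
\E_Q\Delta V=\E_Q\Delta\Lambda=0\quad\text{and}\quad-\log4\leq\Delta W\leq-c\,\alpha(Q)^2.
\end{equation}

\subsubsection{Correcting}
If the chart is ready and $\Phi(A)\geq R_0$, we use the step given by the next lemma.

\begin{lemma}\label{correct}
If $\tau$ is small enough, then every ready chart with $\Phi(A)\geq R_0$ admits a step of the following form. The successors are the children of positive measure, $z,\lambda,\Gamma$ are unchanged, and $\Psi$ is replaced by a smooth map $\Psi'=\Psi\circ\varphi$ with $t_{\Psi'}>0$ on $\overline Q$ and $\omega_Q(\Psi')\lesssim1$. Moreover, for some $\delta\in[\alpha(Q)^2,1]$,
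\[ \E_QV\leq(1-c\delta)V(Q),\quad W(P)\lesssim\delta V(Q)^{1/4},\quad\E_Q\Delta\Lambda\leq C\delta,\quad|\Delta\Lambda|\lesssim1. \]
\end{lemma}

\begin{proof}
By rescaling, assume that $Q=[0,1)^d$ and $\mu=\mu^Q$. Write $\alpha:=\alpha(Q)$, $\omega:=\omega_Q(\Psi)$ and $t:=\min t_\Psi$, so that $\omega\leq\tau^2\alpha t$. Until $\tau$ is fixed at the end of the proof, all constants are independent of $\tau$.

The set $\{\Phi\leq R,\ \det=1\}$ is compact. Hence the derivatives up to order three of $(E,B)\mapsto\Phi(A(I+E)(I+B))$ are $O(1)$ for $|E|,|B|\leq\frac12$. By \eqref{gronwall}, $D\Psi(x)=A(I+O(\omega))$. In particular
\begin{equation}\label{tconst}
t_\Psi=t\,(1+O(\tau^2\alpha))\quad\text{and}\quad\frac1{2t}\leq V(Q)\leq\frac1t.
\end{equation}

We will take $\varphi=\id+v$, where $v$ is smooth, is compactly supported in $(0,1)^d$, and satisfies $|Dv|\lesssim\eta$ for some $\eta\leq\tau$. Then $\varphi$ is a diffeomorphism of $\overline Q$, so (C1) is preserved. Since $|v|\lesssim\eta$, the chain rule and \eqref{gronwall} give
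\begin{equation}\label{chain}
D\Psi'=D\Psi\,(I+Dv+O(\omega\eta))\quad\text{and}\quad\omega_Q(\Psi')\lesssim\omega+\max|D^2v|.
\end{equation}
Put $f:=\Phi(D\Psi')-\Phi(D\Psi)$. By the bound on the mixed derivatives in $E$ and $B$, replacing $D\Psi$ by $A$ in $\Phi(D\Psi(I+Dv))-\Phi(D\Psi)$ causes an error $O(\omega\eta)$. Thus
\begin{equation}\label{taylor}
f=\langle N_A,Dv\rangle+q_A(Dv)+O(\eta^3+\omega\eta).
\end{equation}
In both cases below, $\|f\|_\infty\lesssim\tau t$. Then $t_{\Psi'}=t_\Psi-f/R\geq t/2$, so (C2) holds. We give every successor the number $\rho':=2\omega_Q(\Psi')/t$, so (C3) holds. From \eqref{tconst} and the identity $1/t_{\Psi'}-1/t_\Psi=f/(Rt_\Psi t_{\Psi'})$, we obtain
\begin{equation}\label{driftV}
\E_Q\Delta V\leq\frac1{Rt^2}\left[\int f\,d\mu+C\left(\tau^2\alpha+\frac{\|f\|_\infty}t\right)\|f\|_\infty\right].
\end{equation}

\emph{Case 1: $A$ has property \textup{(I)} of Lemma \ref{alternative}.} Set $\delta:=\alpha^2$. Choose $\psi$ as in the definition of $\alpha$ so that $\xi:=\int\nabla\psi\,d\mu$ satisfies $\alpha/2\leq|\xi|\leq\alpha$. Define
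\[ a:=-\frac{N_A\xi}{|N_A\xi|},\qquad\eta:=\tau\alpha t,\qquad v:=\eta\psi a. \]
Note that $\omega\leq\eta$. By \eqref{taylor}, $\|f\|_\infty\lesssim\eta$ and
\[ \int f\,d\mu=-\eta|N_A\xi|+O(\eta^2)\leq-\alpha\eta\,(c_0/2-C\tau). \]
The other term in the bracket in \eqref{driftV} is $O(\tau\alpha\eta)$. So $\E_Q\Delta V\leq-c\tau\alpha^2/t$ if $\tau$ is small. By \eqref{chain}, $\omega_Q(\Psi')\lesssim\alpha t$, whence $W(P)\lesssim\alpha^2$. Also by \eqref{chain},
\[ \log\det D\Psi'-\log\det D\Psi=\eta\,a\cdot\nabla\psi+O(\eta^2). \]
Integrating, we get $\E_Q\Delta\Lambda\leq C(\eta\alpha+\eta^2)\leq C\alpha^2$.

\emph{Case 2: $A$ has property \textup{(II)}, with vectors $a,b$.} Set $\delta:=1$. Fix $\chi\in C_c^\infty((0,1)^d)$, depending only on $d$, with $0\leq\chi\leq1$ and $\chi=1$ on $Q^\circ$. Define
\[ \eta:=\tau\sqrt t,\qquad M:=\frac1{\tau\eta},\qquad v(x):=\frac\eta M\,\chi(x)\sin(Mb\cdot x+\theta)\,a. \]
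Since $\alpha>0$, we have $\mu(Q^\circ)\geq2^{-d-1}$. So we can choose $\theta\in\{0,\pi/2\}$ with
\[ \int\chi^2\cos^2(Mb\cdot x+\theta)\,d\mu\geq2^{-d-2}. \]
Now $Dv=\eta\chi\cos(Mb\cdot x+\theta)\,ab^T+O(\tau\eta^2)$, and $\omega\leq\tau\eta$. As $\langle N_A,ab^T\rangle=0$, formula \eqref{taylor} becomes
\[ f=\eta^2\chi^2\cos^2(Mb\cdot x+\theta)\,q_A(ab^T)+O(\tau\eta^2). \]
Hence $\|f\|_\infty\lesssim\tau^2t$, and $\int f\,d\mu\leq-c\tau^2t$ if $\tau$ is small. The other term in the bracket in \eqref{driftV} is $O(\tau^4t)$, so $\E_Q\Delta V\leq-c\tau^2/t$. By \eqref{chain}, $\omega_Q(\Psi')\lesssim\eta M=1/\tau$. Therefore
\[ W(P)\leq\log(1+C\tau^{-2}t^{-2})\lesssim_\tau t^{-1/4}. \]

Fix $\tau=\tau(d)$ small enough for both cases, and for \eqref{nearaffine}. The claims on $V$ and $W$ follow from \eqref{tconst}. In both cases $\det D\Psi'\sim\det A\sim\det D\Psi$ on $\overline Q$, so $|\Delta\Lambda|\lesssim1$. This also gives $\E_Q\Delta\Lambda\leq C\delta$ in Case 2.
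\end{proof}

\subsubsection{Compressing and flattening}
It remains to treat ready charts with $\Phi(A)<R_0$. The step is called \emph{compressing} if $\Gamma=\id$, and \emph{flattening} if $\Gamma=S$.

\begin{lemma}\label{big}
There is $p=p(d)>0$ such that every ready chart with $\Phi(A)<R_0$ admits a step with the following properties.
\begin{enumerate}
\item[\textup{(i)}] The chart on each successor $P$, with map $\Psi'$, satisfies $V(P)\leq2$, $W(P)\lesssim1$, $\omega_P(\Psi')\lesssim1$ and $|\Delta\Lambda|\lesssim H$.
\item[\textup{(ii)}] $\E_Q[j^2]\lesssim1$.
\item[\textup{(iii)}] If $\Gamma=\id$, then $\E_Q\Delta\Lambda\leq-pH/4$. If $\Gamma=S$, then $\E_Q\Delta\Lambda\leq C$ and $\E_Q\Delta\iota\leq-p$.
\item[\textup{(iv)}] The derivative of $G\circ\varphi$ satisfies $\sigma_1/\sigma_d\lesssim H$ Lebesgue almost everywhere in $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r:=2^{-m-3}\sigma_d(A)\ell(Q)$. By \eqref{nearaffine}, we have $B(\Psi(x),r)\subset\Psi(\operatorname{int}Q)$ for all $x\in Q^\circ$. Since $\sigma_1(A)\sim\sigma_d(A)$, the map $\Psi$ is $O(r/\ell(Q))$-Lipschitz. Split $Q^\circ$ into $O(1)$ pieces whose images have diameter at most $r/100$, and recall that $\mu(Q^\circ)\geq2^{-d-1}\mu(Q)$. We find a point $y_0$ and a constant $p=p(d)>0$ with
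\begin{equation}\label{heavy}
B(y_0,r)\subset\Psi(\operatorname{int}Q)\quad\text{and}\quad\mu\big(\Psi^{-1}(B(y_0,r/100))\big)\geq p\,\mu(Q).
\end{equation}
We will define a bi-Lipschitz homeomorphism $T$ of $\R^d$ which is the identity outside $B(y_0,r)$, and set $\varphi:=\Psi^{-1}\circ T\circ\Psi$. Then
\[ G\circ\varphi=z+\lambda\,\Gamma\circ T\circ\Psi. \]
The map $T$ depends on a parameter $\theta\in[1,2]$, which is chosen later. We write $\med$ for the median of three numbers.

\emph{The map $T$ when $\Gamma=\id$.} Put $r_\theta:=\theta r/2$ and
\[ T(y):=y_0+\med\left\{2^{1-H},\left(\frac{|y-y_0|}{r_\theta}\right)^{H-1},1\right\}(y-y_0). \]
According to which entry is the median, $G\circ\varphi=z'+\lambda'\,\Gamma'\circ\Psi'$, where $z'$ is a suitable constant and $(\lambda',\Gamma',\Psi')$ is, respectively,
\[ (2^{1-H}\lambda,\id,\Psi),\qquad\big(\lambda r_\theta,S,(\Psi-y_0)/r_\theta\big),\qquad\text{or}\qquad(\lambda,\id,\Psi). \]
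The first formula lowers $\log(\lambda(\det D\Psi)^{1/d})$ by $(H-1)\log2\geq H/4$, and the other two leave it unchanged. We call the first formula \emph{good}. It applies on $\Psi^{-1}(B(y_0,r/100))$. The formula can only change where one of the functions
\[ g_1:=2|\Psi-y_0|/r,\qquad g_2:=4|\Psi-y_0|/r \]
equals $\theta$. Away from those points, $\Psi'$ takes values in $\Omega$ wherever the second formula applies.

\emph{The map $T$ when $\Gamma=S$.} Now $B(y_0,r)\subset\Omega$ by (C1). Choose a smooth function $w$, supported in $B(y_0,r)$, with
\[ 0\leq w\leq r/8,\quad w=r/8\text{ on }B(y_0,r/2),\quad|\nabla w|\leq\tfrac12,\quad|D^2w|\lesssim1/r. \]
Put $u(y):=\log|y|$ and $u_\theta:=u(y_0)-\theta r/100\in(-1,0)$. Define $T(0):=0$ and
\[ T(y):=\exp\Big(\med\big\{-w(y),\,(1-\tfrac1H)(u_\theta-u(y)),\,w(y)\big\}\Big)\,y. \]
This map preserves rays from the origin, and is the identity where $w=0$. Moreover,
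\[ \log|T|=\med\{u-w,\ u_\theta+(u-u_\theta)/H,\ u+w\}. \]
Along each ray, all three entries have derivative in $[1/H,3/2]$ with respect to $u$. So $T$ is a bi-Lipschitz homeomorphism, and it preserves $\Omega$.

Where the middle entry is the median, $S(T(y))=e^{(H-1)u_\theta}y$. Elsewhere $T(y)=T_\pm(y):=e^{\pm w(y)}y$. Thus $G\circ\varphi=z+\lambda'\,\Gamma'\circ\Psi'$, where $(\lambda',\Gamma',\Psi')$ is
\[ (e^{(H-1)u_\theta}\lambda,\id,\Psi)\qquad\text{or}\qquad(\lambda,S,T_\pm\circ\Psi). \]
We again call the first formula \emph{good}. It applies on $\Psi^{-1}(B(y_0,r/100))$, since $|u-u_\theta|\leq r/25<w$ on $B(y_0,r/100)$. We have
\begin{equation}\label{Tpm}
DT_\pm=e^{\pm w}(I\pm y\nabla w^T),\qquad|y\nabla w^T|\leq\tfrac12,\qquad|D^2T_\pm|\lesssim1/r.
\end{equation}
So the good formula lowers $\log(\lambda(\det D\Psi)^{1/d})$, by at most $H$, and the other two change it by $O(1)$. The formula can only change where one of the functions
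\[ g_{1,2}:=\frac{100}r\left(u(y_0)-u\pm\frac H{H-1}\,w\right)\circ\Psi \]
equals $\theta$.

\emph{The successors.} In both cases, $g_1$ and $g_2$ do not depend on $\theta$, and are $O(1/\ell(Q))$-Lipschitz on $\overline Q$. Since $\int_1^2|s-\theta|^{-1/2}\,d\theta\leq4$ for all $s\in\R$, we can choose $\theta\in[1,2]$ with
\begin{equation}\label{theta}
\int_Q\big(|g_1-\theta|^{-1/2}+|g_2-\theta|^{-1/2}\big)\,d\mu\leq8\mu(Q).
\end{equation}
Let $Z:=\{g_1=\theta\}\cup\{g_2=\theta\}$. This set is closed, and $\mu(Z\cap Q)=0$. Consider the maximal dyadic cubes $P\subsetneq Q$ with $\overline P\cap Z=\emptyset$. They cover $Q\setminus Z$. Those of positive measure are the successors.

If $j(P)>1$, then the closure of the parent of $P$ meets $Z$, so $\min_i|g_i-\theta|\lesssim2^{-j(P)}$ on $P$. Hence $j(P)^2\lesssim1+\sum_i|g_i-\theta|^{-1/2}$ on every successor $P$, and (ii) follows from \eqref{theta}.

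\emph{The charts.} A single formula applies on the connected set $\overline P$. We use it to define the chart on $P$; condition (C1) was checked above. By \eqref{nearaffine}, \eqref{Tpm} and \eqref{defR}, each of the listed maps $\Psi'$ satisfies $\Phi(D\Psi')\leq R/2$ on all of $\overline Q$. So $t_{\Psi'}\geq\frac12$ and $V(P)\leq2$. The chain rule and \eqref{Tpm} give
\[ \omega_Q(T_\pm\circ\Psi)\lesssim\omega_Q(\Psi)+\ell(Q)\,\frac{\sigma_1(A)^2}{r\,\sigma_d(A)}\lesssim1, \]
and the other maps $\Psi'$ have $\omega_Q(\Psi')=\omega_Q(\Psi)\leq1$. Taking $\rho':=2\omega_Q(\Psi')$, we get (C3) and (i).

By \eqref{heavy}, the successors with the good formula have total mass at least $p\,\mu(Q)$. This gives (iii). Finally, the derivatives of two Lipschitz maps agree almost everywhere on the set where the maps agree. So (iv) follows from the listed formulas and the bound $\Phi(D\Psi')\leq R/2$.
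\end{proof}

\subsubsection{The iteration}
Let $F_0:=\id$. Declare the cubes in $\calD_0$ of positive measure \emph{active}, and give them the chart $z=0$, $\lambda=1$, $\Gamma=\Psi=\id$, $\rho=0$. These charts have $V\leq2$.

Suppose that $F_n$ has been defined, and that the chart on each active cube $Q\in\calD_n$ represents $F_n$. Perform the appropriate step on each of these cubes, with homeomorphism $\varphi_Q$. Set $F_{n+1}:=F_n\circ\varphi_Q$ on each such $Q$, and $F_{n+1}:=F_n$ elsewhere. Declare all the successors active. The map is not changed on the closure of a successor $P$ until the generation of $P$ is reached. So the chart on $P$ is still valid at that time, and the induction can continue.

Each $F_n$ is a sense-preserving, locally bi-Lipschitz homeomorphism of $\R^d$, and
\begin{equation}\label{nested}
F_{n'}(\overline Q)=F_n(\overline Q),\qquad Q\in\calD_n,\ n'\geq n.
\end{equation}
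By Lemmas \ref{correct} and \ref{big}, and since waiting does not increase $\omega$, every active chart has $\omega_Q(\Psi)\lesssim1$. By \eqref{gronwall}, $\log\det D\Psi$ then oscillates by $O(1)$ on $\overline Q$. In particular $|\Delta\Lambda|\lesssim1$ in a waiting step. Since $|D\Psi|\lesssim(\det D\Psi)^{1/d}$ by (C2), we also get
\begin{equation}\label{diam}
\diam F_n(\overline Q)\lesssim H\,2^{-n}e^{\Lambda(Q)}\quad\text{for every active }Q\in\calD_n.
\end{equation}

\section{The relationship between $F_n$ and $\mu$}

We now show that the maps $F_n$ compress $\mu$ at a rate governed by the square function of Proposition \ref{square}. The first lemma merges $V$ and $W$ into one quantity.

\begin{lemma}\label{potential}
There is $C_1=C_1(d)$ such that $U:=C_1V^{1/4}+W$ satisfies
\[ \E_Q\Delta U\leq\begin{cases}-c\,\alpha(Q)^2&\text{in a waiting step,}\\-\delta&\text{in a correcting step,}\\C&\text{in a compressing or flattening step.}\end{cases} \]
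In every step, $|\Delta U|\lesssim V(Q)^{1/4}+V(P)^{1/4}$ and $\E_Q\Delta V\leq2$.
\end{lemma}

\begin{proof}
By Jensen's inequality, $\E_Q[V^{1/4}]\leq(\E_QV)^{1/4}$. The first case now follows from \eqref{wait}. In the second case, Lemma \ref{correct} gives
\[ \E_Q\Delta U\leq(-cC_1/4+C)\,\delta V(Q)^{1/4}\leq-\delta \]
if $C_1$ is large. The third case follows from Lemma \ref{big}(i). The same three sources give $\E_Q\Delta V\leq2$.

Finally, $|\Delta W|\leq\log4$ in a waiting step. In the other steps the chart is ready, so $W(Q)\leq\log2$, while $W(P)\lesssim V(Q)^{1/4}$. This gives the bound on $|\Delta U|$.
\end{proof}

For an active cube $Q$, let $\Sigma(Q)$ be the sum of $\alpha(Q')^2$ over all dyadic cubes $Q'\supsetneq Q$ with $\ell(Q')\leq1$, active or not. Then $\Delta\Sigma=\alpha(Q)^2$ in waiting and correcting steps, and $0\leq\Delta\Sigma\leq j(P)$ in all steps.

\begin{lemma}\label{super}
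There are $c_1,c_2,c_3>0$ and $H_0\geq2$, depending only on $d$, such that if $H\geq H_0$, then
\[ X:=\Lambda+H\,(c_1\iota+c_2U+c_3\Sigma) \]
satisfies $\E_Q\Delta X\leq0$ for every active cube $Q$.
\end{lemma}

\begin{proof}
Combining \eqref{wait} with Lemmas \ref{correct}, \ref{big} and \ref{potential}, we have
\[ \frac{\E_Q\Delta X}{H}\leq\begin{cases}(-c\,c_2+c_3)\,\alpha(Q)^2&\text{when waiting,}\\(C/H-c_2+c_3)\,\delta&\text{when correcting,}\\-p/4+c_1+C(c_2+c_3)&\text{when compressing,}\\C/H-p\,c_1+C(c_2+c_3)&\text{when flattening.}\end{cases} \]
Take $c_1:=p/8$. Then take $c_2$ small compared with $pc_1$, then $c_3$ small compared with $c_2$, and finally $H_0$ large.
\end{proof}

\begin{proposition}\label{compression}
If $H\geq H_0$, then for $\mu$ almost every $x$,
\[ \log\Big(2^n\diam F_n\big(\overline{Q_n(x)}\big)\Big)\leq-c_3H\sum_{i<n}\alpha(Q_i(x))^2+o(n). \]
\end{proposition}

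\begin{proof}
Fix an active cube $Q^0\in\calD_0$, and use $\mu|_{Q^0}/\mu(Q^0)$ as the probability measure. Almost every $x\in Q^0$ lies in an infinite chain $Q^0\supset Q^1\supset\cdots$, where $Q^{k+1}$ is a successor of $Q^k$. Write $Q^k\in\calD_{n_k}$, and note that $n_k\geq k$.

By Lemma \ref{super}, the increments $Y_k:=X(Q^{k+1})-X(Q^k)$ satisfy $\E[Y_k\mid Q^0,\dots,Q^k]\leq0$. Since $|\Delta\Lambda|\lesssim H$ in all steps, Lemma \ref{potential} gives
\[ |Y_k|\lesssim H\big((n_{k+1}-n_k)+V(Q^k)^{1/4}+V(Q^{k+1})^{1/4}\big). \]
The same lemma gives $\E V(Q^k)\leq2+2k$. By Lemma \ref{big}(ii), $\E[(n_{k+1}-n_k)^2]\lesssim1$. Hence
\[ \E[Y_k^2]\lesssim H^2(1+k)^{1/2}. \]
So (L2) applies to $Y_k-\E[Y_k\mid Q^0,\dots,Q^k]$, and $X(Q^k)\leq o(k)$ almost surely. As $\iota,U\geq0$, we conclude that
\[ \Lambda(Q^k)\leq-c_3H\sum_{i<n_k}\alpha(Q_i(x))^2+o(k). \]
Together with \eqref{diam}, this proves the claim along the sequence $n=n_k$.

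The series $\sum_kk^{-2}(n_{k+1}-n_k)^2$ has finite expectation, so $n_{k+1}-n_k=o(k)$ almost surely. For $n_k\leq n<n_{k+1}$, we have $F_n(\overline{Q_n(x)})\subset F_{n_k}(\overline{Q^k})$ by \eqref{nested}, and $n-n_k=o(n)$. Since $\alpha\leq1$, the claim follows for all $n$.
\end{proof}

\section{Quasiconformality and dimension distortion}

\subsection{Quasiconformality}

\begin{proof}[Proof of Theorem \ref{technical}]
There is $C_2=C_2(d)$ such that
\[ \sigma_1(DF_n)\leq C_2H\,\sigma_d(DF_n)\quad\text{almost everywhere, for all }n. \]
Indeed, on each cube where $F_{n+1}$ differs from $F_n$, the bound for $F_{n+1}$ holds directly. In a correcting step it follows from $\Phi(D\Psi')<R$, and in the other steps it is Lemma \ref{big}(iv).

Set $K_0:=(C_2H_0)^{d-1}$. Given $K\geq K_0$, run the construction with $H:=K^{1/(d-1)}/C_2\geq H_0$. Then every $F_n$ is $K$-quasiconformal and fixes the vertices of the cubes in $\calD_0$. A sequence of $K$-quasiconformal maps of $\R^d$ fixing two given points has a subsequence which converges locally uniformly to a $K$-quasiconformal map \cite[Sections 19--21 and 37]{Va}. Let $F$ be such a limit.

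By \eqref{nested}, $F(Q)\subset F_n(\overline Q)$ for all $Q\in\calD_n$. Propositions \ref{compression} and \ref{square} now give
\[ \log\big(2^n\diam F(Q_n(x))\big)\leq-cH\log\Theta(Q_n(x))+o(n) \]
for $\mu$ almost every $x$, as required.
\end{proof}

\subsection{Dimension distortion}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with the first inequality. If $K<K_0$ or $\dim\mu=d$, the identity map suffices, provided that $C_d\geq K_0^{1/(d-1)}$. Otherwise, let $F$ be the map from Theorem \ref{technical}, and let $\kappa:=cK^{1/(d-1)}$ be the exponent there. Fix $s$ and $b$ with
\[ \dim\mu<s<d\quad\text{and}\quad0<b<1+\kappa(d-s). \]

For $\mu$ almost every $x$, the inequality
\begin{equation}\label{massive}
\mu(Q_n(x))\geq2^{-sn}
\end{equation}
holds for infinitely many $n$ if $\dim=\Hd$, and for all large $n$ if $\dim=\Pd$. For the first claim, note that $\mu\ll\calH^s$ on the set where \eqref{massive} fails for all large $n$. For the second, note that $\mu$ is carried by countably many bounded sets of upper box dimension less than $s$. The cubes of $\calD_n$ which meet one such set and have mass less than $2^{-sn}$ have total mass summable in $n$, so the Borel--Cantelli lemma applies.

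Fix $Q^0\in\calD_0$, and let
\[ \calG_n:=\{Q\in\calD_n:Q\subset Q^0,\ \mu(Q)\geq2^{-sn},\ \diam F(Q)\leq2^{-bn}\}. \]
Let $G_n$ be the union of these cubes. Then $F(G_n)$ is covered by at most $\mu(Q^0)2^{sn}$ sets of diameter at most $2^{-bn}$. Therefore
\[ \Hd F\Big(\limsup_{n\to\infty}G_n\Big)\leq\frac sb\quad\text{and}\quad\Pd F\Big(\liminf_{n\to\infty}G_n\Big)\leq\frac sb. \]
Inequality \eqref{massive} says that $\Theta(Q_n(x))\geq2^{(d-s)n}$. By Theorem \ref{technical}, $\mu$ almost every $x\in Q^0$ lies in $G_n$ for all large $n$ satisfying \eqref{massive}. It follows that $\dim F_\sharp\mu\leq s/b$ for either choice of $\dim$. Letting $b\to1+\kappa(d-s)$ and $s\to\dim\mu$, we obtain
\[ \frac1{\dim F_\sharp\mu}-\frac1d\geq\frac{1+\kappa(d-\dim\mu)}{\dim\mu}-\frac1d=(1+\kappa d)\left(\frac1{\dim\mu}-\frac1d\right). \]
This proves the first inequality.

For the second, we use the following theorem of Kaufman \cite{Ka}, which for quasiconformal maps and Hausdorff dimension goes back to \cite{Ge,GV}. If $f\in W^{1,q}_{\mathrm{loc}}(\R^d,\R^d)$ is continuous, $q>d$, and $\dim\in\{\Hd,\Pd\}$, then
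\[ \dim f(E)\leq\frac{q\dim E}{q-d+\dim E},\qquad E\subset\R^d. \]
Let $F$ be $K$-quasiconformal. By Lemma \ref{gehring}, the theorem applies to $f=F^{-1}$ with an exponent $q$ satisfying $1-d/q\gtrsim K^{-1/(d-1)}$. Taking for $E$ the sets of full $F_\sharp\mu$ measure and rearranging, we get
\[ \frac1{\dim\mu}-\frac1d\geq\left(1-\frac dq\right)\left(\frac1{\dim F_\sharp\mu}-\frac1d\right). \]
This is the second inequality.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dichotomy}]
The dichotomy is trivial if $\dim\mu=0$, and follows from Theorem \ref{main} otherwise. In (a), $\Hd\nu\leq\Hd([0,1]\times E)=1+\Hd E<d$. For (b), apply the dichotomy to $\calH^{d-1}|_{\R^{d-1}\times\{0\}}$, which has packing dimension $d-1$.
\end{proof}

\appendix

\section{A lemma on higher integrability}\label{app}

The following is Gehring's theorem \cite{Ge} with explicit dependence on $K$. The method is standard; we include the proof because the power of $K$ matters in Theorem \ref{main}.

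\begin{lemma}\label{gehring}
There is $c=c(d)>0$ such that every $K$-quasiconformal map $f\colon\R^d\to\R^d$ belongs to $W^{1,d(1+\epsilon)}_{\mathrm{loc}}$, where $\epsilon=cK^{-1/(d-1)}$.
\end{lemma}

\begin{proof}
Write $J:=\det Df$, $\theta:=(d-1)/d$ and $H:=K^{1/(d-1)}$. The isoperimetric inequality for sense-preserving $W^{1,d}$ maps (see \cite{IM}) states that, for every $x$ and almost every $r>0$,
\[ \left(\int_{B(x,r)}J\right)^\theta\lesssim\int_{\partial B(x,r)}|\operatorname{adj}Df|\,d\calH^{d-1}. \]
Here $|\operatorname{adj}Df|=J/\sigma_d(Df)\leq K^{1/d}J^\theta$. Averaging over the radius, we get for every ball $B$
\begin{equation}\label{RH}
\frac1{|B|}\int_BJ\lesssim H\left(\frac1{|2B|}\int_{2B}J^\theta\right)^{1/\theta}.
\end{equation}

Let $w(x):=(1-|x|)_+^dJ(x)$ and $a:=\int_{B(0,1)}J$. Consider a ball $B=B(x,r)$. If $4r\leq1-|x|$, then the weight $(1-|y|)_+^d$ is comparable to a constant on $2B$, so \eqref{RH} holds with $w$ in place of $J$. Otherwise the weight is at most $(5r)^d$ on $B$, and the mean of $w$ over $B$ is $O(a)$. So the centred maximal operator $\mathcal M$ satisfies
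\[ \mathcal Mw\lesssim H\,(\mathcal M(w^\theta))^{1/\theta}+a. \]
Let $\lambda\geq\lambda_0:=Ca$, with $C$ large. Using first the Calder\'on--Zygmund decomposition, and then the last display with the weak type $(1,1)$ inequality, we find
\[ \int_{\{w>\lambda\}}w\lesssim\lambda\,|\{\mathcal Mw>c\lambda\}|\lesssim H^\theta\lambda^{1-\theta}\int_{\{CHw>\lambda\}}w^\theta. \]
Let $0<\epsilon\leq1$ and $T>\lambda_0$. Multiply by $\epsilon\lambda^{\epsilon-1}$, and integrate over $\lambda\in(\lambda_0,T)$. With $I_T:=\int w\min\{w,T\}^\epsilon<\infty$, this gives
\[ I_T-\lambda_0^\epsilon\int w\leq C\epsilon H^\theta\int w^\theta\min\{CHw,T\}^{1-\theta+\epsilon}\leq C'\epsilon H^{1+\epsilon}I_T. \]
If $\epsilon=c/H$ with $c$ small, then $C'\epsilon H^{1+\epsilon}\leq\frac12$. Absorbing the right hand side and letting $T\to\infty$, we get $J\in L^{1+\epsilon}(B(0,\frac12))$. The same holds on every translate of this ball. Since $|Df|^d\leq KJ$, the lemma follows.
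\end{proof}

\end{document}
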